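\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}

\begin{document}

\title{The Liouville property is never stable on non-amenable spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete Riemannian manifold with bounded geometry and positive bottom of
the spectrum may have no non-constant bounded harmonic function. We prove that
this cannot hold throughout its quasi-isometry class: there is always a
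quasi-isometric metric, conformal to the given one in dimension at least
three, whose bounded harmonic functions form an infinite dimensional space.
Likewise, every non-amenable graph of bounded degree acquires such a space
after a bounded change of its conductances. No weaker isoperimetric inequality
has this consequence for graphs.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the relation between the spectrum of a manifold or a
graph and its Liouville property, namely, the constancy of all bounded harmonic
functions. In many situations a positive bottom of the spectrum comes together
with the failure of this property. It is so for simply connected manifolds of
pinched negative curvature, by work of M.T. Anderson, \cite{An}, D. Sullivan,
\cite{Su}, and A. Ancona, \cite{Anc}; for non-amenable groups and the
corresponding Riemannian coverings, see V.A. Kaimanovich and A.M. Vershik,
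\cite{KV}, and T. Lyons and D. Sullivan, \cite{LS}; and for planar graphs, by
I. Benjamini and O. Schramm, \cite{BS1}, and J. Carmesin and A. Georgakopoulos,
\cite{CG}. Each of these results uses an additional structure: hyperbolicity,
a group action, or planarity.

Without such a structure the implication is false. Answering a question of
R. Schoen and S.T. Yau, I. Benjamini and J. Cao, \cite{BC}, constructed simply
connected Liouville manifolds with bounded geometry and positive spectrum. A
very transparent example among graphs, a binary tree with an expander on each
level, was later given by I. Benjamini and G. Kozma, \cite{BK}.\bigskip

Positivity of the spectrum, however, is a property of a whole quasi-isometry
class, while the Liouville property is not. The latter fact was discovered by
T. Lyons, \cite{Ly}; see also \cite{Be}. Let us call a manifold \emph{stably
Liouville} if it is Liouville for every quasi-isometric metric, and a graph
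stably Liouville if it is Liouville for all conductances lying between two
positive constants. Euclidean space is the basic example, by Moser's Harnack
inequality. The counterexamples just mentioned leave open the invariant form of
the question.

\begin{problem}\label{problem}
Can a complete manifold with bounded geometry and positive bottom of the
spectrum, or a non-amenable graph of bounded degree, be stably Liouville?
\end{problem}

We show that the answer is no, with no further assumption. \textit{In both
settings, a bounded perturbation produces an infinite dimensional space of
bounded harmonic functions}. For graphs the edges are left unchanged (Theorem
\ref{th_graph}). For manifolds the result holds in every dimension, and the
perturbation is conformal if the dimension is at least three (Theorem
\ref{th_manifold}). In the last section we show, for graphs, that the linear
isoperimetric inequality cannot be replaced by any weaker one, and that
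perturbations of a fixed size do not suffice.\bigskip

The examples of instability in \cite{Ly}, \cite{Be} are built around a tree, on
which a change of weights moves the random walk to a different thin set; a
related use of an unbalanced tree is sketched in \cite{BK}. In our case the
space is given in advance. It does contain a non-amenable tree, \cite{BS2}, but
a bounded change of weights cannot keep the walk on a subgraph. We work instead
with a flow of positive divergence defined on the whole graph, and we reroute
it at random so that it seldom branches. The points that can be reached by
following the new flow, with a small proportion of mistakes, form a set in
which the walk can be trapped. As in Shannon's random coding argument,
\cite{Sh}, independent choices give disjoint sets.

\section{Drift and bounded harmonic functions}

Throughout, $X$ is an infinite, connected, simple graph whose degrees are at
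most $D$. We write $x\sim y$ for adjacent vertices, and $\partial A$ for the
set of edges with exactly one end in $A\subset X$. A function is
$L$-Lipschitz if it changes by at most $L$ along each edge. A system of
conductances is a positive function $c(x,y)=c(y,x)$ on the edges. It defines
the Laplacian
\[
\Delta_cu(x)=\sum_{y\sim x}c(x,y)\bigl(u(y)-u(x)\bigr)
\]
and a random walk, which moves from $x$ to $y$ with probability proportional to
$c(x,y)$.

\begin{definition}
The graph $X$ is non-amenable if there is $\iota>0$ such that
\begin{equation}\label{iso}
|\partial A|\geq\iota|A|\quad\text{for every finite }A\subset X.
\end{equation}
\end{definition}

Manifolds $(M,g)$ are smooth, connected, without boundary and of dimension
$m\geq2$. We say that $M$ has bounded geometry if it is complete, with bounded
sectional curvature and positive injectivity radius. The bottom of the spectrum
of $-\Delta$ is denoted by $\lambda_0(M)$. A metric $\tilde g$ is
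quasi-isometric to $g$ if $C^{-1}g\leq\tilde g\leq Cg$ for some constant $C$.

We shall produce harmonic functions by means of two standard facts. The first
is a form of the criterion by massive sets; see A. Grigor'yan, \cite{Gr}.

\begin{lemma}\label{lemma_massive}
Consider a random walk as above, or the Brownian motion of a manifold. Suppose
that $U_1,U_2,\dots$ are pairwise disjoint open sets such that
\[
\sup_z\PP_z(\text{the path never leaves }U_i)=1\quad\text{for every }i.
\]
Then the space of bounded harmonic functions has infinite dimension.
\end{lemma}

\begin{proof}
Let $h_i(z)$ be the probability that the path issuing from $z$ stays in $U_i$
from some time on. By the strong Markov property $h_i$ is harmonic. Moreover
$h_i\geq0$, $\sum_ih_i\leq1$ and $\sup h_i=1$. Along a sequence where $h_i\to1$
all the other functions tend to $0$, so the $h_i$ are linearly independent.
\end{proof}

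\begin{lemma}\label{lemma_drift}
Let $Y_j$ be a real process adapted to a filtration $\mathcal F_j$, with
deterministic $Y_0>T$ and $|Y_{j+1}-Y_j|\leq L$. Assume that, for some $a>0$,
\[
\EE(Y_{j+1}-Y_j\mid\mathcal F_j)\geq a\quad\text{on }\{Y_j>T\}.
\]
Then $\PP(Y_j\leq T\text{ for some }j)\leq e^{-\delta(Y_0-T)}$, where
$\delta=\min\{1/L,a/L^2\}$.
\end{lemma}

\begin{proof}
Since $e^{-t}\leq1-t+t^2$ for $|t|\leq1$, the process $e^{-\delta Y_j}$,
stopped when $Y_j\leq T$, is a positive supermartingale. The estimate follows
by optional stopping.
\end{proof}

Our task is therefore to find Lipschitz functions which are positive on
disjoint sets, and whose Laplacians, for suitable conductances, are at least
$1$.

\section{Flows on non-amenable graphs}\label{section flows}

In this section and in the next two we assume (\ref{iso}), we fix a vertex
$o$, and we set
\[
b=\frac{\iota^2}{8D},\qquad q=\frac bD,\qquad p=\frac qD,\qquad
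\Lambda=\frac{\log D}{q}.
\]
Since $\iota\leq D$, we have $q\leq1/8$. A flow is a non-negative function $F$
on ordered pairs of adjacent vertices, and its divergence is
\[
\dv F(x)=\sum_yF(x,y)-\sum_zF(z,x).
\]
It is well known that non-amenability is equivalent to the existence of a
bounded flow with uniformly positive divergence, \cite{BW}. We need such a flow
to climb a Lipschitz height function.

\begin{lemma}\label{lemma_flow}
There are a flow $F$ and a $\Lambda$-Lipschitz function $\eta:X\to\mathbb R$,
with finite sublevel sets, such that $\dv F\geq b$ and
\[
F(x,y)>0\quad\Longrightarrow\quad q\leq F(x,y)\leq1\ \text{ and }\
\eta(y)\geq\eta(x)+1.
\]
\end{lemma}

\begin{proof}
Let $\Delta_1$ be the Laplacian with unit conductances. By the discrete Cheeger
inequality, \cite{Do}, $-\Delta_1\geq\iota^2/(2D)=4b$ on $\ell^2(X)$. Hence
\[
h=(-\Delta_1-2b)^{-1}\delta_o=\int_0^\infty e^{2bt}e^{t\Delta_1}\delta_o\,dt
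\]
is positive, belongs to $\ell^2(X)$, and satisfies
\begin{equation}\label{super}
\sum_{y\sim x}\Bigl(1-\frac{h(y)}{h(x)}\Bigr)\geq2b.
\end{equation}
In particular $h(y)\leq Dh(x)$ for $y\sim x$. Thus $\eta=-q^{-1}\log h$ is
$\Lambda$-Lipschitz and has finite sublevel sets. Put $F(x,y)=1-h(y)/h(x)$ if
this number is at least $q$, and $F(x,y)=0$ otherwise. The stated implication
is clear. Finally,
\[
\sum_yF(x,y)\geq\sum_{y\sim x}\Bigl(1-\frac{h(y)}{h(x)}\Bigr)_+-Dq,\qquad
\sum_zF(z,x)\leq\sum_{z\sim x}\Bigl(\frac{h(z)}{h(x)}-1\Bigr)_+,
\]
and (\ref{super}) gives $\dv F\geq2b-Dq=b$.
\end{proof}

When $F(x,y)>0$ we write $x\to y$ and call this pair an \emph{arrow}, with tail
$x$. There are no cycles of arrows, and each vertex can be reached along arrows
from finitely many vertices only. We may therefore argue by induction along the
arrows. Define
\[
\mu(x)=\sum_yF(x,y),\qquad Q(x,y)=\frac{F(x,y)}{\mu(x)}.
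\]
Then $b\leq\mu\leq D$, the kernel $Q$ is Markovian, $Q\geq p$ on arrows, and
\begin{equation}\label{column}
\sum_x\mu(x)Q(x,y)=\mu(y)-\dv F(y)\leq\mu(y)-b\leq(1-q)\mu(y).
\end{equation}

Now let each vertex $x$ choose a successor $s(x)$ with law $Q(x,\cdot)$,
independently of the other vertices. Few orbits of $s$ pass through a given
point.

\begin{lemma}\label{lemma_tree}
Let $\widehat T_y=\{x:s^j(x)=y\text{ for some }j\geq0\}$ and $t=q^2/2$. Then
\[
\EE\,(1+t)^{|\widehat T_y|}\leq2\quad\text{for every }y\in X.
\]
\end{lemma}

\begin{proof}
A marked tree at $y$ is a finite tree made of arrows and directed towards its
root $y$, together with a set $S$ of its vertices which contains every vertex
with no incoming arrow in the tree. The tree may consist of $y$ alone. Its
weight is $t^{|S|}\prod Q$, the product being taken over its arrows. Let $W(y)$
be the sum of these weights.

The orbits of a non-empty set $S\subset\widehat T_y$, followed up to $y$, form
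a marked tree all of whose arrows are of the form $x\to s(x)$. For a given tree
this event has probability $\prod Q$. Expanding the power, we get
$\EE(1+t)^{|\widehat T_y|}\leq1+W(y)$. Removing the root shows that
\[
1+W(y)\leq(1+t)\prod_{x\to y}\bigl(1+Q(x,y)W(x)\bigr).
\]
Put $\beta=b/D^2$, so that $t=\beta b-\beta^2D^2/2$. If $W(x)\leq\beta\mu(x)$
whenever $x\to y$, then (\ref{column}) yields
\[
\log\bigl(1+W(y)\bigr)\leq t+\beta\bigl(\mu(y)-b\bigr)
=\beta\mu(y)-\frac{\beta^2D^2}{2}\leq\log\bigl(1+\beta\mu(y)\bigr).
\]
By induction $W\leq\beta\mu\leq1$ everywhere.
\end{proof}

\section{Random rerouting of a flow}

We would like to send everything that leaves $x$ along the single arrow
$x\to s(x)$. The resulting flow is in general unbounded, so some branching must
be retained. The next proposition says that very little is needed.

By an \emph{itinerary} we mean a finite walk in $X$ each of whose steps is
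declared to be either an arrow, traversed in its own direction, or a \emph{free
step}, which may follow any edge in either direction. The declaration is part
of the data. Let $a(\gamma)$ and $e(\gamma)$ be the numbers of arrows and of
free steps of $\gamma$, and let $Q(\gamma)$ be the product of $Q$ over its
arrows, counted with multiplicity. We say that $\gamma$ is \emph{carried} by a
flow if that flow is positive on all the arrows of $\gamma$.

\begin{proposition}\label{prop_thin}
For every $\theta>1$ there are constants $R,C_1$, depending only on $D,\iota$
and $\theta$, and a random flow $F^*$, such that
\begin{equation}\label{thin1}
F^*\leq RF,\qquad\dv F^*=\dv F,
\end{equation}
and, for every itinerary $\gamma$,
\begin{equation}\label{thin2}
\PP(\gamma\text{ is carried by }F^*)\leq
C_1^{\,e(\gamma)+1}\,\theta^{a(\gamma)}\,Q(\gamma).
\end{equation}
\end{proposition}

\begin{proof}
Let $n\geq4\Lambda^2$ be a large integer, and divide $X$ into the layers
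\[
X_k=\{kn\leq\eta<(k+1)n\},\qquad k\in\mathbb Z.
\]
An edge joins vertices in the same layer or in consecutive layers. For
$y\in X_k$ put $T_y=\widehat T_y\cap X_k$. Call $y\in X_k$ \emph{open} if either
\begin{itemize}
\item[(a)] $\eta(y)\geq(k+1)n-\sqrt n$, or
\item[(b)] $y$ can be reached along arrows from some $z\in X_k$ with
$|T_z|>n^2$, the case $z=y$ being included.
\end{itemize}
Otherwise $y$ is \emph{closed}. Note that if $x\to y$ lie in the same layer and
$x$ is open, then so is $y$. Set $Q^*(x,\cdot)=Q(x,\cdot)$ for open $x$, and
$Q^*(x,\cdot)=\delta_{s(x)}$ for closed $x$. The rows of $Q^*$ indexed by $X_k$
depend only on the restriction of $s$ to $X_k$. Define inductively
\[
\mu^*(y)=\dv F(y)+\sum_x\mu^*(x)Q^*(x,y),\qquad F^*(x,y)=\mu^*(x)Q^*(x,y).
\]
Then $\dv F^*=\dv F$, and $F^*$ is positive exactly where $Q^*$ is.\smallskip

\emph{The flow is bounded.} Put $R=2Dn^2/q$. We show by induction on $k$ that
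$F^*\leq RF$ on the arrows with tail in $X_k$, and that $F^*\leq2F$ on those
going from $X_k$ to $X_{k+1}$. The induction starts because $X_k$ is empty for
very negative $k$. Assume the claim for $k-1$.

If $y\in X_k$ is closed, then so is every vertex of $X_k$ from which $y$ can be
reached. Therefore
\[
\mu^*(y)=\sum_{x\in T_y}\Bigl(\dv F(x)+\sum_{z\in X_{k-1}}F^*(z,x)\Bigr)
\leq\sum_{x\in T_y}2\mu(x)\leq2Dn^2,
\]
and $F^*\leq RF$ on the arrows leaving $y$. If $y$ is open and $F^*\leq RF$ on
the arrows entering $y$, then $\mu^*(y)\leq R\mu(y)$, and again $F^*\leq RF$ on
the arrows leaving $y$. This proves the first part of the claim.

For the second part, consider the sets of open vertices
\[
V_j=\{y\in X_k:\eta(y)\geq(k+1)n-\sqrt n+j\Lambda\},\qquad j\geq0.
\]
If $x\to y\in V_{j+1}$, then $x\in V_j$. Thus, on $V_{j+1}$,
\[
\mu^*(y)-\mu(y)=\sum_x\bigl(\mu^*(x)-\mu(x)\bigr)Q(x,y),
\]
and (\ref{column}) gives $\mu^*-\mu\leq(1-q)^jR\mu$ on $V_j$. Take
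$j=\lfloor\sqrt n/\Lambda\rfloor-1$. Then $V_j$ contains the tails of all
arrows from $X_k$ to $X_{k+1}$, and $(1-q)^jR\leq1$ if $n$ is large. This
proves the claim, and hence (\ref{thin1}).\smallskip

\emph{Crossing one layer.} A \emph{crossing} of $X_k$ is an itinerary
$\gamma=(x_0\to\dots\to x_l)$ with $x_0,\dots,x_{l-1}\in X_k$,
$x_l\in X_{k+1}$ and $\eta(x_0)<kn+\Lambda$. Its length satisfies
$n/\Lambda-1\leq l\leq n$. At most $\sqrt n+1$ of its tails satisfy (a). If one
of them satisfies (b), then $|T_z|>n^2$ for some $z$ within distance $2n$ of
$x_0$. If none does and $\gamma$ is carried by $F^*$, then $s(x_i)=x_{i+1}$ for
every tail not satisfying (a). Using Lemma \ref{lemma_tree} and
$Q(\gamma)\geq p^n$, we obtain
\begin{equation}\label{cross}
\begin{split}
\PP(\gamma\text{ is carried by }F^*)
&\leq\Bigl(p^{-\sqrt n-1}+2p^{-n}D^{2n+1}(1+t)^{-n^2}\Bigr)Q(\gamma)\\
&\leq\theta^{\,l}Q(\gamma),
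\end{split}
\end{equation}
provided $n$ is large. We now fix $n$.\smallskip

\emph{General itineraries.} The $e=e(\gamma)$ free steps cut $\gamma$ into
$e+1$ runs of arrows, some of which may be empty. In each run, group the arrows
according to the layer of their tail. Each group has at most $n$ arrows, and all
groups but the first and the last are crossings. Discard these two groups from
every run. Among the remaining crossings, keep only the first crossing of each
layer. Between two crossings of $X_k$ there is a free step from $X_{k+1}$ to
$X_k$, so at most $e$ further groups are discarded. In all, we have discarded at
most $(3e+2)n$ arrows.

The crossings we have kept lie in distinct layers. Hence the events that they
are carried by $F^*$ are independent. Multiplying the estimates (\ref{cross}),
and recalling that $Q\geq p$ on the discarded arrows, we get (\ref{thin2}) with
$C_1=p^{-3n}$.
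\end{proof}

\section{The Liouville property on non-amenable graphs}

We can now construct the functions asked for in Section 2.

\begin{proposition}\label{prop_phi}
There are constants $K,L$, depending only on $D$ and $\iota$, a sequence of
$L$-Lipschitz functions $\varphi_i$ on $X$, and conductances $c_i$ with values
in $\{1,\dots,K\}$, such that
\[
\Delta_{c_i}\varphi_i\geq1\ \text{ on }X,\qquad\sup\varphi_i=+\infty,
\]
and the sets $\{\varphi_i>0\}$, $i\geq1$, are pairwise disjoint.
\end{proposition}

\begin{proof}
On the space $\ell^2(X,1/\mu)$ consider the operators
\[
\mathcal Qf(y)=\sum_xf(x)Q(x,y),\qquad\mathcal Af(y)=\sum_{x\sim y}f(x).
\]
By the Cauchy--Schwarz inequality and (\ref{column}),
\[
\frac{\mathcal Qf(y)^2}{\mu(y)}\leq(1-q)\sum_x\frac{f(x)^2}{\mu(x)}Q(x,y),
\]
so that $\|\mathcal Q\|\leq\sqrt{1-q}$. Since $b\leq\mu\leq D$, we also have
$\|\mathcal A\|\leq D/\sqrt q$. Choose $\theta>1$ with
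$\theta^2\sqrt{1-q}<1$, and let $F^*,R,C_1$ be given by Proposition
\ref{prop_thin}. Then choose $\tau\in(0,1)$ such that
\[
\theta^2\sqrt{1-q}+C_1\tau D/\sqrt q<1.
\]
Define the random function
\[
Z(x)=\sum_\gamma\theta^{a(\gamma)}\tau^{e(\gamma)},
\]
where $\gamma$ ranges over the itineraries from $o$ to $x$ which are carried by
$F^*$. By (\ref{thin2}),
\[
\EE Z\leq C_1\sum_{j\geq0}
\bigl(\theta^2\mathcal Q+C_1\tau\mathcal A\bigr)^j\delta_o .
\]
The series converges in norm. Hence $\EE Z\in\ell^2(X)$, and almost surely $Z$
is finite everywhere. Clearly $Z>0$. Appending one step to an itinerary shows
that
\begin{equation}\label{Z}
Z(y)\geq\tau Z(x)\ \text{ if }y\sim x,\qquad
Z(y)\geq\theta Z(x)\ \text{ if }F^*(x,y)>0.
\end{equation}

Take independent copies $(F_i^*,Z_i)$, $i\geq1$, and put
\[
\varphi_i=\log\frac{Z_i}{2^i\|\EE Z\|_{\ell^2(X)}}.
\]
For $i\neq j$, independence and Markov's inequality give
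\[
\PP\bigl(\{\varphi_i>0\}\cap\{\varphi_j>0\}\neq\emptyset\bigr)
\leq\sum_x\frac{(\EE Z(x))^2}{2^{i+j}\|\EE Z\|_{\ell^2(X)}^2}=2^{-i-j}.
\]
Since $\sum_{1\leq i<j}2^{-i-j}=1/3$, we can fix a realization in which all the
$Z_i$ are finite and the sets $\{\varphi_i>0\}$ are pairwise disjoint.

By (\ref{Z}), $\varphi_i$ is $L$-Lipschitz with $L=\log(1/\tau)$, and it
increases by at least $\log\theta$ along every arrow on which $F_i^*>0$. One
such arrow leaves each vertex, so $\sup\varphi_i=+\infty$. Put $H=(1+DL)/b$ and
\[
c_i(x,y)=c_i(y,x)=1+\Bigl\lfloor
\frac{HF_i^*(x,y)}{\varphi_i(y)-\varphi_i(x)}\Bigr\rfloor
\quad\text{if }F_i^*(x,y)>0,
\]
and $c_i=1$ on the other edges. This is well defined, because an edge supports
at most one arrow, and $c_i\leq1+HR/\log\theta$. On every edge,
\[
c_i(x,y)\bigl(\varphi_i(y)-\varphi_i(x)\bigr)
\geq H\bigl(F_i^*(x,y)-F_i^*(y,x)\bigr)-L.
\]
Summing over $y$ we conclude that $\Delta_{c_i}\varphi_i\geq Hb-DL=1$.
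\end{proof}

\begin{theorem}\label{th_graph}
Let $X$ be a connected, non-amenable graph of bounded degree. Then there are
conductances $c$ on the edges of $X$, with values in $\{1,\dots,K\}$, for which
the space of bounded harmonic functions has infinite dimension. The constant
$K$ depends only on $D$ and $\iota$.
\end{theorem}

\begin{proof}
Let $U_i=\{\varphi_i>L\}$. An edge meeting $U_i$ has both ends in
$\{\varphi_i>0\}$, so it meets no other $U_j$. Put $c=c_i$ on the edges meeting
$U_i$, and $c=1$ elsewhere. Then $\Delta_c\varphi_i\geq1$ on $U_i$. Along the
random walk of $c$, the function $\varphi_i$ satisfies the assumptions of Lemma
\ref{lemma_drift} with $T=L$ and $a=1/(DK)$. Since $\sup\varphi_i=+\infty$,
Lemma \ref{lemma_massive} applies.
\end{proof}

If each edge $xy$ is replaced by $c(x,y)$ parallel paths of length two, then the
harmonic functions of $c$ extend to harmonic functions of the simple random
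walk. This gives the unweighted version.

\begin{corollary}
Every connected, non-amenable graph of bounded degree is roughly isometric to a
graph of bounded degree whose simple random walk is not Liouville.
\end{corollary}

\section{The Liouville property on manifolds with positive spectrum}

The aim of this section is the following

\begin{theorem}\label{th_manifold}
Let $(M,g)$ have bounded geometry, dimension $m\geq2$, and $\lambda_0(M)>0$.
Then there is a smooth metric $\tilde g$, quasi-isometric to $g$, whose bounded
harmonic functions form a space of infinite dimension. If $m\geq3$, then
$\tilde g$ can be taken conformal to $g$.
\end{theorem}

Since the Liouville property is not preserved by rough isometries, the usual
discretization, \cite{Ka}, is not enough. We shall draw a graph inside $M$ and
reproduce its conductances by means of a weight.

After scaling, we may assume that $|\mathrm{Sec}|\leq\varepsilon^2$ and that
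the injectivity radius is at least $1/\varepsilon$, where
$\varepsilon=\varepsilon(m)$ is small. In this section $C$ denotes constants
depending only on $m$. They remain valid when $\varepsilon$ is decreased.

Let $X\subset M$ be a maximal set of points at mutual distance at least $1$. We
use a variant of the Gabriel graph: distinct points $x,y\in X$ are adjacent if
\begin{equation}\label{gabriel}
d(x,z)^2+d(z,y)^2\geq d(x,y)^2+\tfrac12\quad
\text{for every }z\in X\setminus\{x,y\}.
\end{equation}
Taking $z$ within distance $1$ of the midpoint, we see that edges have length
less than $5$. Hence the degrees are at most $C$. If (\ref{gabriel}) fails for
some $z$, then both $d(x,z)^2$ and $d(z,y)^2$ are less than
$d(x,y)^2-\frac12$. By iteration, $X$ is connected, and the graph distance of
$x$ and $y$ is bounded in terms of $d(x,y)$.

Orient each edge $e=xy$ arbitrarily, say from $x$ to $y$, and identify it with
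the geodesic $\exp_x(t\xi_e)$, $0\leq t\leq l_e$. Call the part
$\frac13\leq t\leq\frac23$ its middle piece. The parts $t\leq\frac13$ and
$t\geq\frac23$ are its arms at $x$ and at $y$, respectively.

\begin{lemma}\label{lemma_sep}
If $\varepsilon$ is small, there is $r=r(m)\in(0,1/100)$ such that arms at
distinct vertices are at distance at least $10r$, and each middle piece is at
distance at least $10r$ from every other edge.
\end{lemma}

\begin{proof}
Otherwise, let $\varepsilon$ and $r$ tend to $0$ and pass to a limit in normal
coordinates. We obtain two distinct segments in $\mathbb R^m$, whose endpoints
satisfy (\ref{gabriel}), and which meet at a point that is not a common
endpoint. Then either an endpoint of one segment is interior to the other, or
the segments are the diagonals of a plane convex quadrilateral. In both cases an
endpoint $z$ of one segment sees the other segment $xy$ under an angle at least
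$\pi/2$. This contradicts (\ref{gabriel}).
\end{proof}

Let $\Theta_e$ be the set of unit vectors at $x$ making an angle at most
$r/100$ with $\xi_e$, and let $d\xi$ be its normalized spherical measure. The
points $\exp_x(t\xi)$, with $\xi\in\Theta_e$ and $0\leq t\leq l_e$, form a tube,
and each of them lies within $r/10$ of $\exp_x(t\xi_e)$. We use $(t,\xi)$ as
coordinates in this tube and denote by $P_e$ its part
$\frac13\leq t\leq\frac23$. Let $S_x$ be the union of the ball $B_x=B_r(x)$ and
of the parts of the tubes corresponding to the arms at $x$. Put
$S=\bigcup_xS_x$.

By Lemma \ref{lemma_sep} there is a partition of unity $\{\chi_x\}$ on $M$, made
of $C$-Lipschitz functions supported in the balls $B_6(x)$, such that
\[
\chi_x=1\ \text{ on }S_x,\qquad
\chi_x=2-3t,\quad\chi_y=3t-1\ \text{ on }P_e,\ e=xy.
\]
Indeed, these prescriptions, completed by zero, are uniformly Lipschitz on
$Y=S\cup\bigcup_eP_e$. Extend them to non-negative Lipschitz functions supported
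in $B_6(x)$, add $\min\{d(\cdot,Y),(2-d(\cdot,x))_+\}$, and divide by the sum.

For $u:X\to\mathbb R$ we write $\hat u=\sum_xu(x)\chi_x$. If $u$ is the
indicator function of a finite set $A$, then
\[
C^{-1}\lambda_0(M)|A|\leq\lambda_0(M)\int_M\hat u^2
\leq\int_M|\nabla\hat u|^2\leq C|\partial A|.
\]
Thus $X$ is non-amenable.

\begin{proposition}\label{prop_transfer}
Let $c$ be conductances on $X$ with values in $[1,K]$, and let $\varphi$ be an
$L$-Lipschitz function with $\Delta_c\varphi\geq1$. Then there are a measurable
function $\sigma$ and a uniformly continuous function
$\Phi\in W^{1,2}_{loc}(M)$ such that
\[
1\leq\sigma\leq K',\qquad|\Phi-\hat\varphi|\leq K',\qquad
\dv(\sigma\nabla\Phi)\geq1\ \text{ weakly on }M.
\]
The constant $K'$ and the modulus of continuity of $\Phi$ depend only on $m$,
$K$ and $L$.
\end{proposition}

\begin{proof}
We denote by $C'$ constants depending only on $m,K,L$. Let $\rho_e$ be the
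function supported in $P_e$ such that
$\rho_e\,d\mathrm{vol}=\frac13\,dt\,d\xi$. Then $\rho_e\leq C$, and for
$e=xy$,
\begin{equation}\label{tube}
\int_M\rho_e\langle\nabla\hat u,\nabla f\rangle
=\bigl(u(y)-u(x)\bigr)J_e(f),
\end{equation}
where
\[
J_e(f)=\int_{\Theta_e}\bigl(f(\tfrac23,\xi)-f(\tfrac13,\xi)\bigr)\,d\xi .
\]
For $N\geq K$, to be chosen later, set
\[
\sigma=1+N\sum_ec(e)\rho_e+N^2\mathbf 1_S,\qquad
\En(f)=\int_M\sigma|\nabla f|^2.
\]

\emph{Two inequalities.} Call $f$ \emph{balanced} if $\int_{B_x}f=0$ for every
$x\in X$. In the tube of $e=xy$, the points with $r/2<t<r$ lie in $B_x$, and
those with $l_e-r/2<t<l_e$ lie in $B_y$. Integrate along the radial geodesics
starting from these points, and use the Poincar\'e inequality on the two balls.
For balanced $f$ this gives
\begin{equation}\label{trace}
\begin{split}
\int_{\Theta_e}\bigl(f(\tfrac13,\xi)^2+f(\tfrac23,\xi)^2\bigr)\,d\xi
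&\leq C\int_{S_x\cup S_y}|\nabla f|^2\\
&\leq\frac{C}{N^2}\int_{S_x\cup S_y}\sigma|\nabla f|^2.
\end{split}
\end{equation}
Since $Nc(e)\leq N^2$, one more radial integration bounds
$Nc(e)\int\rho_ef^2$ by $C\int_{S_x\cup S_y\cup P_e}\sigma|\nabla f|^2$.
Moreover, the Poincar\'e inequality on the balls $B_1(x)$, which cover $M$ with
bounded overlap, gives $\int f^2\leq C\int|\nabla f|^2$. Therefore, for balanced
$f$ with compact support,
\begin{equation}\label{poincare}
\int_Mf^2+\int_{M\setminus S}\sigma f^2\leq C\,\En(f).
\end{equation}

\emph{The correction term.} Let $\Omega_j$ be a smooth, relatively compact
exhaustion of $M$. By (\ref{poincare}) there is a balanced
$\psi_j\in W^{1,2}_0(\Omega_j)$ such that
\begin{equation}\label{weak}
-\int_M\sigma\langle\nabla(\hat\varphi+\psi_j),\nabla f\rangle=\int_Mf
\end{equation}
for every balanced $f\in W^{1,2}_0(\Omega_j)$.

Fix $x_0\in X$ and let $\omega=\hat u$, where $u(x)=e^{-\alpha d(x_0,x)}$ and
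$0<\alpha\leq1$. Then $|\nabla\omega|\leq C\alpha\omega$, and $\omega$ is
constant on each $S_x$. In particular $v=\omega\psi_j$ and $\omega v$ are
balanced. By (\ref{poincare}) we can choose $\alpha=\alpha(m)$ so that
\[
\int_M\sigma\psi_j^2|\nabla\omega|^2\leq\tfrac12\En(v).
\]
We then require $(m-1)\varepsilon\leq\alpha$. By the Bishop volume estimate,
$\int\omega^2\leq C$ and $\sum_xu(x)^2\leq C$. Taking $f=\omega v$ in
(\ref{weak}), and using (\ref{tube}) and the fact that $\nabla\hat\varphi=0$
almost everywhere on $S$, we obtain
\begin{align*}
\tfrac12\En(v)
&\leq\int_M\sigma\langle\nabla\psi_j,\nabla(\omega^2\psi_j)\rangle\\
&\leq C'\int_M\omega\bigl(|v|+|\nabla v|\bigr)+C'N\sum_e|J_e(\omega v)|
\leq C'\En(v)^{1/2}.
\end{align*}
The last step follows from (\ref{trace}), (\ref{poincare}) and the
Cauchy--Schwarz inequality. Hence $\En(v)\leq C'$, and consequently
\begin{equation}\label{local}
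\int_{B_{10}(x_0)}\bigl(\psi_j^2+\sigma|\nabla\psi_j|^2\bigr)\leq C',
\end{equation}
with $C'$ independent of $j$, $x_0$ and $N$. A subsequence of $\psi_j$ converges
weakly in $W^{1,2}_{loc}$ to a function $\psi$. This function satisfies
(\ref{local}) for every $x_0$, and (\ref{weak}) for every balanced $f$ with
compact support. Put $\Phi=\hat\varphi+\psi$.\smallskip

\emph{The sign of the Laplacian.} Let $f$ be any test function and let
$\bar f_x$ be its mean over $B_x$. Then $f-\sum_x\bar f_x\chi_x$ is balanced.
It follows that
\[
\dv(\sigma\nabla\Phi)=1+\sum_x\frac{\nu_x}{\mathrm{vol}B_x}\mathbf 1_{B_x},
\]
where
\[
\nu_x=-\int_M\sigma\langle\nabla\Phi,\nabla\chi_x\rangle-\int_M\chi_x .
\]
By (\ref{tube}), $-\int\sigma\langle\nabla\hat\varphi,\nabla\chi_x\rangle$
differs from $N\Delta_c\varphi(x)$ by at most $C'$. Since
$\En(\chi_x)\leq C'N$, (\ref{local}) shows that the contribution of $\psi$ is at
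most $C'\sqrt N$. Thus
\[
|\nu_x-N\Delta_c\varphi(x)|\leq C'\sqrt N.
\]
Fix $N=N(m,K,L)$ so large that every $\nu_x$ is non-negative. Then
$1\leq\dv(\sigma\nabla\Phi)\leq C'$. The local boundedness and H\"older
estimates of De Giorgi and Moser, \cite[Theorems 8.17 and 8.22]{GT}, apply to
$\Phi-\varphi(x_0)$ on $B_{10}(x_0)$. Together with (\ref{local}), they give the
bound on $\Phi-\hat\varphi$ and the modulus of continuity.
\end{proof}

It remains to turn the weights into a smooth metric.

\begin{proof}[Proof (of Theorem \ref{th_manifold})]
Apply Proposition \ref{prop_transfer} to the pairs $(c_i,\varphi_i)$ of
Proposition \ref{prop_phi}. We obtain pairs $(\sigma_i,\Phi_i)$, with bounds
independent of $i$.

Define a measurable field $H_i$ of symmetric endomorphisms of $TM$ as follows.
If $m\geq3$, let $H_i=(\log\sigma_i)\mathrm{Id}$. If $m=2$, let $H_i$ be the
trace-free endomorphism having $\nabla\Phi_i$ as an eigenvector with eigenvalue
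$\log\sigma_i$, and let $H_i=0$ where $\nabla\Phi_i=0$. In both cases
$\|H_i\|\leq\log K'$ and $e^{H_i}\nabla\Phi_i=\sigma_i\nabla\Phi_i$.

Let $\delta>0$. By local mollification, a partition of unity and dominated
convergence, there is a smooth field $\widetilde H_i$, scalar if $m\geq3$ and
trace-free if $m=2$, such that $\|\widetilde H_i\|\leq\log K'$ and
\[
E_i=(e^{\widetilde H_i}-e^{H_i})\nabla\Phi_i\quad\text{satisfies}\quad
\|E_i\|_{L^2(M)}\leq\delta .
\]
The operators $\mathcal L_i=\dv(e^{\widetilde H_i}\nabla\,\cdot\,)$ are
uniformly elliptic, with constants independent of $i$ and $\delta$, and
$\mathcal L_i\Phi_i\geq1+\dv E_i$.

Fix $z\in M$, and let $w$ be the $\mathcal L_i$-harmonic function on $B_1(z)$
with boundary values $\Phi_i$. By the maximum principle $w-\Phi_i\geq w_1+w_2$,
where $w_1,w_2\in W^{1,2}_0(B_1(z))$ solve $-\mathcal L_iw_1=1$ and
$-\mathcal L_iw_2=\dv E_i$. On $B_{1/2}(z)$ the Green function of
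$\mathcal L_i$ is comparable with the Euclidean one, \cite{LSW}, so that
$w_1\geq2a>0$ there. The energy estimate bounds $\|w_2\|_{L^2}$ by a constant
times $\delta$. Finally, the H\"older estimate gives a modulus of continuity
for $w-\Phi_i$ on $B_{1/2}(z)$. All these bounds are independent of $i,z$ and
$\delta$. Hence, if $\delta$ is small enough,
\begin{equation}\label{gain}
w(z)\geq\Phi_i(z)+a.
\end{equation}

The sets $\{\varphi_i>0\}$ are pairwise disjoint and
$|\Phi_i-\hat\varphi_i|\leq K'$. Thus, for large $T$, the $3$-neighborhoods of
the sets $\{\Phi_i>T\}$ are pairwise disjoint. Let $U_i$ be the
$2$-neighborhood of $\{\Phi_i>T\}$. Choose a smooth function
$0\leq\zeta_i\leq1$, supported in $U_i$ and equal to $1$ on the
$1$-neighborhood of $\{\Phi_i>T\}$, and put
$G=\exp(\sum_i\zeta_i\widetilde H_i)$. Define
\[
\tilde g=G^{2/(m-2)}g\ \text{ if }m\geq3,\qquad
\tilde g=g(G^{-1}\cdot,\cdot)\ \text{ if }m=2.
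\]
In the first case $G$ is a scalar, and in the second $\det G=1$. In both cases
$\tilde g$ is smooth and quasi-isometric to $g$, and $\Delta_{\tilde g}$ is a
positive multiple of $\dv(G\nabla\,\cdot\,)$.

Run the Brownian motion of $\tilde g$ from a point $z_0$. Let $z_1$ be its exit
point from the $g$-ball $B_1(z_0)$, let $z_2$ be its subsequent exit point from
$B_1(z_1)$, and so on. The process $\Phi_i(z_j)$ has bounded increments. By
(\ref{gain}), its conditional mean increment is at least $a$ as long as
$\Phi_i(z_j)>T$. If it stays above $T$, the path never leaves $U_i$. Since
$\sup\Phi_i=+\infty$, Lemmas \ref{lemma_drift} and \ref{lemma_massive} complete
the proof.
\end{proof}

In dimension two harmonic functions are conformally invariant, so $\tilde g$
cannot in general be conformal to $g$. The theorem then reads as follows.

\begin{corollary}
Every hyperbolic Riemann surface whose Poincar\'e metric has positive
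injectivity radius and positive bottom of the spectrum is quasiconformally
equivalent to a surface carrying infinitely many linearly independent bounded
harmonic functions.
\end{corollary}

\section{On the isoperimetric condition and the size of the perturbation}

We show that Theorem \ref{th_graph} is sharp by slowing down the example of
\cite{BK}.

\begin{example}\label{example}
For $i\geq2$ let $\Gamma_i$ be a cubic graph with $2^i$ vertices, and assume
that these graphs form an expander family; see \cite{HLW}. Thus, for some
$\gamma\in(0,1)$, every set $A$ containing at most half of the vertices of
$\Gamma_i$ satisfies $|\partial A|\geq\gamma|A|$, and the first non-zero
eigenvalue of the Laplacian of $\Gamma_i$ is at least $\gamma$.

Let $n_2\leq n_3\leq\cdots$ be positive integers. List $n_2$ copies of
$\Gamma_2$, then $n_3$ copies of $\Gamma_3$, and so on, and call them the levels
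$V_0,V_1,\dots$. Join each vertex of $V_{k+1}$ to one vertex of $V_k$, its
parent, in such a way that all vertices of $V_k$ have the same number, one or
two, of children. The resulting graph has degrees at most $6$.
\end{example}

\begin{theorem}\label{th_sharp}
\emph{(a)} Let $\kappa:[1,\infty)\to(0,1]$ be non-increasing and tend to $0$.
Then there is a stably Liouville graph of bounded degree which satisfies, for
some $\iota>0$,
\[
|\partial A|\geq\iota\,\kappa(|A|)\,|A|\quad
\text{for every finite non-empty set }A.
\]

\emph{(b)} For every $K\geq1$ there is a non-amenable graph with degrees at most
$6$ which is Liouville for all conductances with values in $[1,K]$.
\end{theorem}

\begin{proof}
Consider the graph of Example \ref{example} and put
$W_k=V_0\cup\dots\cup V_k$. Let $A$ be a finite set. If $A$ contains at most
half of every level, then $|\partial A|\geq\gamma|A|$. Otherwise, let $V_j$ be
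the last level of which it contains more than half, and write $|V_j|=2^i$, so
that $|A|>2^{i-1}$. The trees of descendants of the vertices in $A\cap V_j$ are
infinite and disjoint, and each contains an edge of $\partial A$. Using also the
expansion of the later levels, we get
\[
|\partial A|\geq2^{i-1}+\gamma|A\setminus W_j|.
\]
Since $|W_j|\leq n_i2^{i+1}$, it follows that
\begin{equation}\label{profile}
|\partial A|\geq\min\Bigl\{\gamma,\frac1{4n_i}\Bigr\}|A|.
\end{equation}

Next, we use an energy argument of Saint-Venant type. Let $1\leq c\leq K$ and
$\Delta_cu=0$. Denote by $\En_k$ the sum of $c(x,y)(u(y)-u(x))^2$ over the edges
contained in $W_k$, and by $\bar u_k$ the mean of $u$ over $V_k$. Multiply the
equation by $u-\bar u_k$ and sum over $W_k$. By the Cauchy--Schwarz inequality
and the spectral gap of $V_k$,
\begin{align*}
\En_k&=\sum_{\substack{x\in V_k,\ y\in V_{k+1}\\ x\sim y}}
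c(x,y)\bigl(u(x)-\bar u_k\bigr)\bigl(u(y)-u(x)\bigr)\\
&\leq\Bigl(\frac{2K}{\gamma}(\En_k-\En_{k-1})\Bigr)^{1/2}
(\En_{k+1}-\En_k)^{1/2}
\leq\sqrt{K/\gamma}\,(\En_{k+1}-\En_{k-1}).
\end{align*}
Hence $\En_{k+1}\geq(1+\sqrt{\gamma/K})\En_{k-1}$. On the other hand, if $u$ is
bounded, then $\En_k=O(k|V_k|)$. Therefore every bounded harmonic function is
constant as soon as
\begin{equation}\label{slow}
\limsup_{k\to\infty}\frac{\log|V_k|}{k}
<\frac12\log\bigl(1+\sqrt{\gamma/K}\bigr).
\end{equation}

To prove (a), take $n_i=\lceil1/\kappa(2^{i-1})\rceil$. Then (\ref{profile})
gives the isoperimetric inequality. Since $n_i\to\infty$, the left hand side of
(\ref{slow}) vanishes, and (\ref{slow}) holds for every $K$. To prove (b), take
all the $n_i$ equal to an integer $n$. The graph is non-amenable by
(\ref{profile}), and the left hand side of (\ref{slow}) is $(\log2)/n$. It
suffices to choose $n$ large.
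\end{proof}

Thus, among graphs of bounded degree, an isoperimetric inequality of the above
form excludes the stable Liouville property exactly when it is linear.
Homogeneity may allow one to say more; see \cite{BR} for related instability
phenomena on groups. Our method needs a flow of uniformly positive divergence,
and we do not settle the following question.

\begin{problem}
Can the Cayley graph of an amenable group of exponential growth be stably
Liouville?
\end{problem}

\end{document}
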